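\documentclass{amsart}
\usepackage{fullpage}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Per}{\mathcal P}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Sf}{\mathsf S}
\newcommand{\Lf}{\mathsf L}
\newcommand{\bom}{\boldsymbol\omega}
\newcommand{\ch}[1]{\langle #1\rangle}
\DeclareMathOperator{\Capa}{cap}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sech}{sech}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[The log-gas on arbitrarily many arcs]{Uniform asymptotics of the log-gas on arbitrarily many arcs via Szeg\H{o} kernels, and applications to gap probabilities}
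\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the probability that all eigenvalues of a random $n\times n$ unitary matrix lie in a closed subset $E$ of the circle. The classical asymptotic theory treats a fixed number of arcs. We prove a formula which holds for every $n$ and for any number of arcs in any position, and more generally for every set satisfying the Parreau--Widom condition. Its remainder is at most an absolute constant times the number of gaps visible at scale $n$, and this order is optimal. A nonlocal perimeter takes the place of the familiar logarithmic term. We obtain the corresponding formula for the sine kernel determinant, and we determine the norms of the orthogonal polynomials on every closed set of positive length to within a factor of two, in every degree. The basis of the analysis is an exact factorization of the probability into a power of the capacity, a theta function, and the determinant of a matrix with spectrum in $[1/2,1]$.
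\end{abstract}
\maketitle
\tableofcontents

\section{Motivation and Background}

Identify $\T=\R/2\pi\Z$ with the unit circle, and write $\ch{x}=2|\sin(x/2)|$. This paper concerns the integrals
\begin{equation}\label{Dn}
D_n(E)=\frac1{n!}\int_E\cdots\int_E\ \prod_{j<k}\ch{x_j-x_k}^2\ \frac{dx_1}{2\pi}\cdots\frac{dx_n}{2\pi},
\end{equation}
where $E\neq\T$ is a closed set of positive length. We seek a description of $D_n(E)$ that remains valid when the components of $E$ are numerous, very short or very close together, in a way that may depend on $n$.

Let $U=\T\setminus E$, and call its components $I_1,I_2,\dots$ the gaps. Let $\mu$ be the equilibrium measure of $E$ and $\Capa E$ its logarithmic capacity. On the gaps, the Green function of $\Omega=\overline\C\setminus E$ with pole at $\infty$ is
\[
G(x)=\int\log\ch{x-y}\,d\mu(y)-\log\Capa E .
\]
Put $h_j=\sup_{I_j}G$ and $U_n=\{x\in U:\ nG(x)>1\}$, and define
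\begin{equation}\label{PN}
\Per_n(E)=\int_{U_n}\int_E\frac{dy\,dx}{\ch{x-y}^2},\qquad
\Nc_n(E)=1+\sum_j\min(1,nh_j).
\end{equation}

Suppose that $E$ consists of $g$ disjoint nondegenerate arcs. Let $\omega_k(z)$ be the harmonic measure in $\Omega$ of the $k$-th arc, let $\bom=(\omega_1,\dots,\omega_{g-1})$, and let $\Gamma$ be the matrix with entries $\int_\Omega\nabla\omega_k\cdot\nabla\omega_l$, $k,l\le g-1$. We set
\begin{equation}\label{theta}
\theta(v)=\sum_{p\in\Z^{g-1}}\exp\Big(-\frac\pi2\,p\cdot\Gamma p+2\pi i\,p\cdot v\Big),\qquad
\Theta_n(E)=\frac{\theta(n\bom(\infty))}{\theta(0)},
\end{equation}
with $\theta=1$ if $g=1$. For a general $E$, let $E^{(m)}$ be $\T\setminus\bigcup_{j\le m}I_j$ with its isolated points discarded, and put $\Theta_n(E)=\lim_m\Theta_n(E^{(m)})$. We show in Section \ref{sec:exact} that this limit exists and is positive.

Our main results are Theorems \ref{main}, \ref{sine}, \ref{norms} and \ref{factor}. We begin with the principal one.

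\begin{thm}\label{main}
There is an absolute constant $C$ such that, for every $n\ge1$ and every $E$ with $\sum_jh_j<\infty$,
\begin{equation}\label{mainf}
\log D_n(E)=n^2\log\Capa E+\log\Theta_n(E)-\frac1{16}\Per_n(E)+r_n(E),\qquad |r_n(E)|\le C\,\Nc_n(E).
\end{equation}
In particular, $|r_n(E)|\le 2Cg$ for every union of $g$ arcs, whatever their lengths and positions.
\end{thm}

{\bf Remark:} The hypothesis $\sum h_j<\infty$ is the Parreau--Widom condition, and it says only that the bound in (\ref{mainf}) is finite. If $E$ is a fixed union of $g$ arcs, then $G$ vanishes like a square root at the $2g$ endpoints. Hence $\Per_n(E)=4g\log n+O(1)$, and the third term becomes $-\frac g4\log n+O(1)$.

The order of the remainder cannot be improved. Remove from $\T$ a gap of small fixed length $\ell$, let $E$ be the preimage of what is left under $x\mapsto gx$, and take $n=g$. Then $D_n=(1-\ell/2\pi)^g$, $(\Capa E)^{n^2}=\cos^g(\ell/4)$, $\Theta_n=1$ and $\Per_n=0$. So $r_n$ is a nonzero constant times $g$.

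Throughout, $C$ denotes an absolute constant which may change from line to line, and from now on the constants in $O(\cdot)$ are absolute too. The next three subsections describe settings in which (\ref{Dn}) arises, and what we prove in each.

\subsection{Motivation: a log-gas on insulated conductors}
The integral (\ref{Dn}) is the partition function of $n$ unit charges confined to $E$. Dyson's continuum approximation \cite{Dy62} replaces it by $(\Capa E)^{n^2}$. This ignores the fact that each arc carries a whole number of particles, which matters a great deal when some arcs are short. It is therefore natural to introduce
\[
\mathcal E_n(E)=\min_\sigma\iint\log\frac1{\ch{x-y}}\,d\sigma(x)\,d\sigma(y).
\]
The minimum is over signed measures of finite energy on $E$ which have total mass $n$ and give integer mass to each arc.

\begin{cor}\label{energy}
For every union $E$ of $g$ arcs and every $n\geq 1$,
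\[
\log D_n(E)=-\mathcal E_n(E)-\frac1{16}\Per_n(E)+O(g),\qquad 0\le\frac1{16}\Per_n(E)\le\frac g4\log\Big(1+\frac ng\Big)+\frac g2 .
\]
\end{cor}

Thus electrostatics with integer charges gives the free energy up to $o(n)$ for all configurations of $o(n)$ arcs.

\subsection{Motivation: gap probabilities for random matrices}
By Weyl's integration formula, $D_n(E)$ is the probability that a Haar distributed unitary matrix of size $n$ has no eigenvalue in $U$. Its bulk scaling limit is the Fredholm determinant of the kernel
\[
K_s(x,y)=\frac{\sin s(x-y)}{\pi(x-y)}.
\]

In this subsection only, let $U\subset\R$ be a union of bounded open intervals $I_1,\dots,I_g$ with disjoint closures. Let $G(z,w)$ be the Green function of $(\C\setminus\R)\cup U$. Let $\omega_1,\dots,\omega_{g-1}$ be the harmonic measures, in this domain, of the bounded components of $\R\setminus U$, and define $\theta$ by (\ref{theta}). Put
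\[
M(x)=\frac1\pi\int_UG(x,y)\,dy,\qquad \alpha=\frac1\pi\int_UM(x)\,dx,\qquad \mathbf V=\frac1\pi\int_\R\bom(x)\,dx .
\]
For $U=(-1,1)$, for example, $M(x)=\sqrt{1-x^2}$ and $\alpha=1/2$.

\begin{thm}\label{sine}
For every such $U$ and every $s>0$,
\[
\log\det(I-K_s)_{L^2(U)}=-\alpha s^2+\log\frac{\theta(s\mathbf V)}{\theta(0)}-\frac1{16}\int_{\{x\in U:\,sM(x)>1\}}\int_{\R\setminus U}\frac{dy\,dx}{(x-y)^2}+r,
\]
where $|r|\le C\big(1+\sum_j\min(1,s\max_{I_j}M)\big)$.
\end{thm}

\subsection{Motivation: orthogonal polynomials}
By Heine's formula, $D_n(E)$ is the Toeplitz determinant with symbol $\mathbf 1_E$. If $\Phi_n$ is the monic orthogonal polynomial of degree $n$ in $L^2(E,dx/2\pi)$, then $\|\Phi_n\|^2=D_{n+1}/D_n$, where $D_0=1$. For a fixed finite union of arcs, the behavior of these norms as $n\to\infty$ was found by Widom \cite{W69}. We prove a statement which involves no limit, and in which even the Parreau--Widom condition is absent.

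\begin{thm}\label{norms}
For every closed set $E\ne\T$ of positive length and every $n\ge0$,
\[
\frac12\,(\Capa E)^{2n+1}\,\frac{\Theta_{n+1}(E)}{\Theta_n(E)}\ \le\ \|\Phi_n\|^2\ \le\ (\Capa E)^{2n+1}\,\frac{\Theta_{n+1}(E)}{\Theta_n(E)} .
\]
\end{thm}

\subsection{A short history of the problem}
For one interval, Dyson \cite{Dy62} predicted the leading term of the sine kernel determinant, and des Cloizeaux and Mehta \cite{CM} predicted the term $-\frac14\log s$. Widom \cite{W71} found the asymptotics of $D_n$ for one arc, including the constant. The corresponding constant for the sine kernel was established by Krasovsky \cite{Kr} and by Ehrhardt \cite{Eh}. The case of one gap has recently been treated at every inverse temperature \cite{Beta1,Beta2}.

For several fixed intervals, Widom \cite{W95} obtained the leading term and detected the oscillations. Deift, Its and Zhou \cite{DIZ} expressed these by a theta function, using Riemann--Hilbert analysis. Fahs and Krasovsky \cite{FK2} determined the logarithmic coefficient and the constant for two intervals, and proposed a formula for any fixed number. On the circle, Marchal \cite{Ma1,Ma2} derived expansions for fixed unions of arcs from the multi-cut theory of Borot and Guionnet \cite{BG}.

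These expansions are more precise than (\ref{mainf}) where they apply, but their errors depend on the configuration, and degenerations have had to be studied one at a time. The closest work to ours is \cite{FK1,FK2}, which describes the transition in which two gaps merge into one, as well as the separation of two gaps. For symbols with a fixed number of Fisher--Hartwig singularities, Fahs \cite{Fa} obtained asymptotics up to a bounded factor, uniformly in their positions. To our knowledge, no formula in the literature covers all configurations of $g$ arcs, or controls the dependence of the error on $g$. Theorem \ref{main} does both.

\subsection{An exact factorization}
Define $\Delta_n(E)$ by
\begin{equation}\label{Delta}
D_n(E)=(\Capa E)^{n^2}\,\Theta_n(E)\,e^{-\Delta_n(E)} .
\end{equation}
All of our results come from an exact expression for this quantity. For a finite union of arcs we introduce in Section \ref{sec:szego} the Hardy space $\Hc$ of $\Omega$, a projection $P$ of rank $n$ in $\Hc$, and the operator $T$ whose quadratic form is the integral of $|F|^2$ over the gaps.

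\begin{thm}\label{factor}
For every finite union of arcs we have $0\le T\le I$, and
\[
D_n(E)=(\Capa E)^{n^2}\ \frac{\theta(n\bom(\infty))}{\theta(0)}\ \det\big(P(I+T)^{-1}P\big)_{P\Hc}.
\]
\end{thm}

The Toeplitz matrix has exponentially small eigenvalues. In Theorem \ref{factor} their effect has been moved into two explicit factors, and the matrix that remains has its spectrum in $[1/2,1]$. Its determinant can then be evaluated by integrating a one-point density, and a rough estimate of that density suffices.

\begin{rem}
The factorization resembles the identity of Geronimo--Case and Borodin--Okounkov \cite{GC,BO}, which requires a nonvanishing symbol, and the operator identities used for one interval in \cite{Eh}. The explicit factors come from Fay's identity \cite{Fay}. They are the analogue of the exact Hankel determinant for Akhiezer's weight found by Chen and Its \cite{CI}. The comparison of the Szeg\H{o} and Cauchy kernels which produces the last factor is familiar from the work of Kerzman and Stein \cite{KS}, and of Murai \cite{Mu} on analytic capacity.
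\end{rem}

Section \ref{sec:app} deduces Corollary \ref{energy} and Theorem \ref{sine} from Theorem \ref{main}. Section \ref{sec:szego} sets up the Hardy space and diagonalizes $T$. Section \ref{sec:exact} proves Theorems \ref{factor} and \ref{norms} and estimates the density. Section \ref{sec:proof} proves Theorem \ref{main}. The Appendix derives the form of Fay's identity that we use.

\section{Integer charges and the sine kernel}\label{sec:app}

\subsection{The theta function and integer charges}
We prove Corollary \ref{energy}. Write $\sigma=n\mu+\sigma_0$. The potential of $\mu$ is constant on $E$ and $\sigma_0$ has mass zero, so the energy of $\sigma$ is $-n^2\log\Capa E$ plus that of $\sigma_0$.

Prescribe the charges $q\in\R^{g-1}$ of $\sigma_0$ on the first $g-1$ arcs. The energy is least when the potential is constant on each arc, that is, of the form $\mathrm{const}+b\cdot\bom$. Green's formula then gives $q=\Gamma b/2\pi$, and the energy is $Q(q)=2\pi\,q\cdot\Gamma^{-1}q$. With $v=n\bom(\infty)$, we conclude that
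\[
\mathcal E_n(E)=-n^2\log\Capa E+d,\qquad d=\min_{N\in\Z^{g-1}}Q(N-v).
\]
By Poisson summation, $\Theta_n=\sum_Ne^{-Q(N-v)}\big/\sum_Ne^{-Q(N)}$.

If $y\in\Z^{g-1}-v$ attains $d$, then $e^{-Q(y+p)}+e^{-Q(y-p)}\ge2e^{-d-Q(p)}$ for all $p$. Hence $\Theta_n\ge e^{-d}$. For an upper bound we use the standard splitting of a lattice modulo $2$ (compare \cite{ADS}). Let $y$ minimize $Q$ in one of the $2^{g-1}$ classes of $\Z^{g-1}-v$ modulo $2\Z^{g-1}$. For $p\in\Z^{g-1}$,
\[
2Q(y+2p)\ge Q(y+2p)+Q(y)=2Q(y+p)+2Q(p)\ge 2d+2Q(p).
\]
Hence $\Theta_n\le2^{g-1}e^{-d}$. The first assertion of the corollary now follows from Theorem \ref{main}. The second is Lemma \ref{green}(b) below. \qed

\subsection{The scaling limit}
We prove Theorem \ref{sine}. Put $Y=n/s$, and let $E$ be the image of $\overline\R\setminus U$ under $x\mapsto(x+iY)/(x-iY)$. Then $D_n(E)$ is the Fredholm determinant, over the gaps, of the Dirichlet kernel. In the variable $x$ this kernel converges uniformly on $U\times U$ to $K_s$ as $n\to\infty$. Thus $D_n(E)\to\det(I-K_s)_{L^2(U)}$.

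The matrix $\Gamma$ and the form $dx\,dy/(x-y)^2$ are M\"obius invariant, so only the pole $iY$ of the Green function depends on $n$. Poisson's formula in the upper half-plane gives
\[
nG(x,iY)=\frac s\pi\int_UG(x,y)\frac{Y^2\,dy}{y^2+Y^2}\ \uparrow\ sM(x),\qquad
n\bom(iY)=\frac s\pi\int_\R\bom(y)\frac{Y^2\,dy}{y^2+Y^2}\ \to\ s\mathbf V .
\]
The mean of the Green function over the circle is $-\log\Capa E$, and so
\[
-n^2\log\Capa E=\frac s\pi\int_UnG(x,iY)\frac{Y^2\,dx}{x^2+Y^2}\ \to\ \alpha s^2 .
\]
By monotone convergence, $\Per_n(E)$ tends to the double integral in Theorem \ref{sine}. Finally $nh_j\le s\max_{I_j}M$. The theorem follows on letting $n\to\infty$ in (\ref{mainf}). \qed

\section{The Hardy space of a slit domain and its Szeg\H{o} kernel}\label{sec:szego}

In this section $E$ is a union of $g$ arcs. Rotate the circle so that the point $1$ lies in a gap, and pull everything back to the real line by $x\mapsto(x+i)/(x-i)$. We keep the same letters for the transferred objects. Thus
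\[
E=[a_1,b_1]\cup\dots\cup[a_g,b_g],\qquad a_1<b_1<\dots<b_g,
\]
and one of the $g$ gaps contains $\infty$. We write $G(z,w)$ for the Green function of $\Omega$. Then $G(x)=G(x,i)$, and $\mu$ is harmonic measure seen from $i$. Subscripts $\pm$ denote boundary values from the half-planes $\C_\pm$.

\subsection{A covering map}
We use the function that appears in Pommerenke's work \cite{Po} on the analytic capacity of linear sets,
\[
u(z)=\frac12\int_E\frac{dx}{x-z},\qquad
e^{2u(z)}=\prod_{k=1}^g\frac{z-b_k}{z-a_k}=1+\sum_{k=1}^g\frac{\gamma_k}{a_k-z},\quad\gamma_k>0 .
\]
It satisfies $|\Im u|<\pi/2$ in $\Omega$ and $\Im u_\pm=\pm\pi/2$ on $E$. On each gap, $u$ increases from $-\infty$ to $+\infty$. Let $x_j(t)$ be the point of the $j$-th gap at which $u=t$. Since $e^{2u}$ has degree $g$, these are all the solutions of $u=t$.

Define a measure on $U$ by
\[
d\nu(x)=u'(x)\,dx=\frac12\Big(\int_E\frac{dy}{(x-y)^2}\Big)dx .
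\]
On the circle it is given by the same formula with $\ch{x-y}$ in place of $x-y$. In particular $\Per_n(E)=2\nu(U_n)$.

\begin{lem}\label{green}
{\rm(a)} For $y\in U$ we have $\int_UG(x,y)\,d\nu(x)=\pi^2/2$.

{\rm(b)} $\nu(U_n)\le2g\log(1+n/g)+4g$.
\end{lem}

\begin{proof}
For $w\in\Omega$,
\[
\sum_jG(x_j(t),w)=\log\left|\frac{e^{u(w)}+e^t}{e^{u(w)}-e^t}\right|\le\log\coth\frac{|t-\Re u(w)|}2 ,
\]
with equality if $w\in U$. Indeed the first two expressions, as functions of $w$, are harmonic apart from the same logarithmic poles, and both vanish on $E$. Integration in $t$ gives (a).

Now take $w=i$ and put $\tau=|t-\Re u(i)|$. The number of $j$ with $x_j(t)\in U_n$ is at most $g$, and also at most $n\log\coth(\tau/2)\le2n/(e^\tau-1)$. Use the first bound for $\tau\le\log(1+n/g)$ and the second elsewhere, and integrate in $t$. This gives (b).
\end{proof}

\subsection{The Hardy space}
Let $\Hc=\Hc(E)$ consist of the analytic functions on $\C\setminus E$ whose restrictions to $\C_\pm$ lie in the Hardy spaces $H^2(\C_\pm)$. These are exactly the Cauchy transforms
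\[
F(z)=\Cc j(z)=\frac1{2\pi i}\int\frac{j(x)\,dx}{x-z},\qquad j=F_+-F_-\in L^2(E).
\]
We give $\Hc$ the norm
\[
\|F\|^2=\frac1{4\pi}\int_E\big(|F_+|^2+|F_-|^2\big)\,dx .
\]
Since $H^2(\C_+)$ and $H^2(\C_-)$ are orthogonal in $L^2(\R)$,
\begin{equation}\label{pyth}
\frac1{4\pi}\int_E|j|^2dx=\|F\|^2+\frac1{2\pi}\int_U|F|^2dx .
\end{equation}
The left side is at most $2\|F\|^2$, because $|j|^2\le2(|F_+|^2+|F_-|^2)$. So $\Hc$ is complete, and the operator
\[
R:\Hc\to L^2(U),\qquad RF=(2\pi)^{-1/2}F|_U,
\]
is a contraction. We put $T=R^*R$, so that $0\le T\le I$. We let $P$ be the orthogonal projection whose kernel consists of the functions vanishing to order at least $n$ at $i$. Note that a bounded analytic function on $\Omega$ acts on $\Hc$ by multiplication, with norm at most its supremum.

The reproducing kernel of $\Hc$ is classical. We include the computation to fix its normalization.

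\begin{lem}
The reproducing kernel of $\Hc$ is
\begin{equation}\label{S}
S_w(z)=S(z,w)=\frac{2}{z-\bar w}\sinh\frac{u(z)-\overline{u(w)}}2 .
\end{equation}
In particular $S(x,x)=u'(x)$ on $U$, and $S(z,z)=\sin(\Im u(z))/\Im z$ off the real axis.
\end{lem}

\begin{proof}
The function $S_w$ is $O(1/z)$ at infinity and $O(|z-e|^{-1/4})$ at each endpoint $e$, so it lies in $\Hc$. Let $w\notin\R$ and $\chi(z)=\cosh\frac12(u(z)-u(w))$. On $E$ we have $\overline{u_\pm}=u_\pm\mp i\pi$, and therefore $\overline{(S_w)_\pm}=\mp2i\chi_\pm/(x-w)$. Thus
\[
(F,S_w)=\frac1{2\pi i}\int_E\frac{(F\chi)_+-(F\chi)_-}{x-w}\,dx=F(w)\chi(w)=F(w).
\]
Cauchy's formula applies here because $F\chi/(z\pm i)$ is a product of two functions in $H^2(\C_\pm)$. The case $w\in U$ follows by continuity.
\end{proof}

\subsection{Diagonalization on the gaps}
The next lemma is a form of the diagonalization of the Hilbert transform on several intervals \cite{KP,CH}.

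\begin{lem}\label{diag}
Let $A\subset U$ have $\nu(A)<\infty$, and let $\Pi$ be multiplication by $\mathbf 1_A$. Then
\[
\Tr\,\Pi\log(I+RR^*)\Pi=\tfrac18\nu(A).
\]
\end{lem}

\begin{proof}
For $x\in U$ put $V(x)=e^{-u(x)}\big(\sqrt{\gamma_k}/(a_k-x)\big)_{k=1}^g$. The partial fraction expansion of $e^{2u}$ gives
\[
V(x)\cdot V(y)=\frac{2\sinh(u(x)-u(y))}{x-y}.
\]
Hence $\mathbf e(x)=V(x)/\sqrt{2u'(x)}$ is a unit vector, and $\mathbf e(x_1(t)),\dots,\mathbf e(x_g(t))$ is an orthonormal basis of $\C^g$ for each $t\neq0$. The integral kernel of $RR^*$ is
\[
\frac{S(x,y)}{2\pi}=\sqrt{u'(x)u'(y)}\ \mathbf e(x)\cdot\mathbf e(y)\ \kappa(u(x)-u(y)),\qquad\kappa(t)=\frac1{2\pi\cosh(t/2)} .
\]

Consider the unitary map of $L^2(U)$ onto $L^2(\R;\C^g)$ which sends $f$ to the function $t\mapsto\sum_j(f\mathbf e/\sqrt{u'})(x_j(t))$. It turns $RR^*$ into convolution with $\kappa$, whose Fourier multiplier is $\sech\pi\xi$. It turns $\Pi$ into multiplication by a projection of rank $\#\{j:x_j(t)\in A\}$, and the integral of this rank is $\nu(A)$. The trace is therefore
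\[
\frac{\nu(A)}{2\pi}\int_\R\log(1+\sech\pi\xi)\,d\xi .
\]
The integral equals $\pi/4$. Indeed, $\int\log(1+\cos a\,\sech\pi\xi)\,d\xi$ vanishes at $a=\pi/2$ and has derivative $-2a/\pi$.
\end{proof}

\subsection{An inner function}
The function $e^{-nG}$ need not be the modulus of a single-valued analytic function. As in \cite{W69}, this is repaired by adding a few zeros.

\begin{lem}\label{inner}
There are points $y_1,\dots,y_q$ in the bounded gaps, with $q\le g-1$, and an analytic function $\varphi$ on $\Omega$ such that
\[
-\log|\varphi(z)|=nG(z,i)+\sum_{l=1}^qG(z,y_l).
\]
The projection $P_\varphi$ onto $\Hc\ominus\varphi\Hc$ satisfies $P_\varphi\ge P$ and $\operatorname{rank}(P_\varphi-P)\le g-1$, and
\[
\|P_\varphi S_z\|^2=S(z,z)\big(1-|\varphi(z)|^2\big).
\]
\end{lem}

\begin{proof}
The harmonic conjugate of $G(\cdot,y)$ has period $\pm2\pi\omega_k(y)$ around $[a_k,b_k]$. With $\varpi_k=\omega_{k+1}+\dots+\omega_g$, we therefore need $n\varpi_k(i)+\sum_l\varpi_k(y_l)\in\Z$ for $1\le k\le g-1$.

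Let $y_l$ range over $[b_l,a_{l+1}]$ with its endpoints identified. As $y_l$ crosses this interval, $\varpi_k(y_l)$ increases by $\delta_{kl}$. The map $(y_l)\mapsto(\sum_l\varpi_k(y_l))_k$ between $(g-1)$-dimensional tori thus has degree one, and is onto. Choose a solution, and omit any $y_l$ that is an endpoint.

Since $|\varphi|\to1$ at $E$, multiplication by $\varphi$ is an isometry of $\Hc$. Its range consists of the functions in $\ker P$ which vanish at the $y_l$. This range has reproducing kernel $\varphi(z)\overline{\varphi(w)}S(z,w)$, and the remaining assertions follow.
\end{proof}

\section{The determinant and the density: exact formula and estimates}\label{sec:exact}

\subsection{The exact formula}
For $c\in\C^n$ consider the functional
\[
\lambda_c(F)=\sum_{k=0}^{n-1}c_k\frac{F^{(k)}(i)}{k!}=\frac1{2\pi i}\int_Ejf_c\,dx,\qquad f_c(x)=\sum_{k=0}^{n-1}\frac{c_k}{(x-i)^{k+1}} .
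\]
Write $\lambda_c(F)=(F,F_c)$. The functions $F_c$ fill out $P\Hc$. We compare two positive Hermitian forms on $\C^n$:
\[
\Sf(c)=\|F_c\|^2,\qquad\Lf(c)=\frac1\pi\int_E|f_c|^2dx .
\]

\begin{proof}[Proof of Theorem \ref{factor}]
The number $\Lf(c)$ is the squared norm of $\lambda_c$ when $\Hc$ is equipped with the quadratic form $\frac1{4\pi}\int_E|j|^2$. By (\ref{pyth}) this form is $((I+T)F,F)$. Hence $\Lf(c)=((I+T)^{-1}F_c,F_c)$, and
\begin{equation}\label{ratio}
\tfrac12\Sf\le\Lf\le\Sf,\qquad \frac{\det\Lf}{\det\Sf}=\det\big(P(I+T)^{-1}P\big)_{P\Hc}.
\end{equation}

It remains to compute the two determinants. In the variable $\zeta=(x+i)/(x-i)$, the number $\Lf(c)$ is the integral of $|\sum c_k((\zeta-1)/2i)^k|^2$ over the arcs, against normalized arc length. A triangular change of basis gives $\det\Lf=2^{n-n^2}D_n(E)$.

For $\Sf$ we use the following identity, which is derived in the Appendix. For distinct $z_1,\dots,z_n\in\C_+$,
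\begin{equation}\label{fay}
\det\big[S(z_j,z_l)\big]=2^n\,\frac{\theta\big(\sum_j\bom(z_j)\big)}{\theta(0)}\prod_j\mathsf c(z_j)\prod_{j\ne l}e^{-G(z_j,z_l)},\qquad \mathsf c(w)=\lim_{z\to w}\frac{e^{-G(z,w)}}{|z-w|}.
\end{equation}
Divide by $\prod_{j<l}|z_j-z_l|^2$ and let all the $z_j$ tend to $i$. The left side tends to $\det\Sf$. Also $\mathsf c(i)=\frac12\Capa E$, where the capacity is that of the original subset of the circle. Therefore
\begin{equation}\label{detS}
\det\Sf=2^{n-n^2}(\Capa E)^{n^2}\Theta_n(E).
\end{equation}
Together with (\ref{ratio}), this proves the theorem.
\end{proof}

We record a fact that will be used twice.

{\bf Observation 1}: If a Hermitian matrix with spectrum in $[1/2,1]$ is compressed to a subspace of codimension $d$, its determinant is multiplied by a number in $[1,2^d]$. The reason is that the Schur complement also has its spectrum in $[1/2,1]$.

\begin{proof}[Proof of Theorem \ref{norms}]
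By (\ref{Delta}), the claim is that $0\le\Delta_{n+1}-\Delta_n\le\log2$. For a finite union of arcs this follows from Theorem \ref{factor} and Observation 1, since the spaces $P\Hc$ increase with $n$.

For a general $E$, transfer all the $E^{(m)}$ to the line by the same map. Their functions $u$ converge locally uniformly in $\C_+$, so $\det\Sf$ converges by (\ref{S}). Moreover $D_n(E^{(m)})\to D_n(E)>0$ and $\Capa E^{(m)}\to\Capa E>0$. By (\ref{detS}), $\Theta_n(E^{(m)})$ has a limit, which is positive because $\Delta_n(E^{(m)})\ge0$. Thus
\begin{equation}\label{limit}
\Delta_n(E^{(m)})\to\Delta_n(E),
\end{equation}
and the inequalities pass to the limit.
\end{proof}

\subsection{The Green function in a gap}
For the rest of this section $E$ is again a union of $g$ arcs. In this subsection we work in the angle variable. Extend $G$ to complex angles by
\begin{equation}\label{Gt}
\widetilde G(w)=\int\log\big|2\sin\tfrac12(w-y)\big|\,d\mu(y)-\log\Capa E .
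\end{equation}
This is the average of the Green functions with poles at $0$ and $\infty$, evaluated at $e^{iw}$. In $\C_+$ the function $\widetilde G(w)-\frac12\Im w$ is bounded, periodic and harmonic, so it is the Poisson integral of $\mathbf 1_UG$. The normal derivative of $\widetilde G$ on an arc is $\pi\rho$, where $\rho$ is the density of $\mu$. Consequently
\begin{equation}\label{rho}
\rho(y)=\frac1{2\pi}+\frac1{\pi^2}\int_U\frac{G(x)\,dx}{\ch{x-y}^2}\qquad\text{for $y$ in the interior of $E$.}
\end{equation}

The next lemma is the source of the uniformity in the position of the arcs.

\begin{lem}\label{level}
For every gap $I$ and every $s>0$ we have $\nu\{x\in I:\ s\le G(x)\le2s\}\le C$.
\end{lem}

\begin{proof}
Let $I=(0,\ell)$. By symmetry it suffices to treat the part of the set in $(0,\ell/2]$. Let $x_1$ and $x_2$ be its smallest and largest points. On $I$ we have $-G''(x)=\int_E\rho(y)\ch{x-y}^{-2}dy$. So $G$ is concave, and $G\ge s$ on $[x_1,x_2]$.

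Let $J=\{t\in[x_1,x_2/3]:-t\in E\}$. For almost every $t\in J$, (\ref{rho}) and the inequality $\ch{x+t}\le x+t$ give
\[
\rho(-t)\ge\frac s{\pi^2}\Big(\frac1{x_1+t}-\frac1{x_2+t}\Big)\ge\frac s{4\pi^2t}.
\]
For these $t$ we also have $\int_0^{x_2}x(x+t)^{-2}dx\ge\log2-\frac12>\frac16$. Since $G$ vanishes at $0$ and $\ell$, we may represent it by the Green function of $-d^2/dx^2$ on $I$, and we find
\[
2s\ge G(x_2)\ge\int_0^{x_2}\frac{x(\ell-x_2)}\ell\,\big(-G''(x)\big)\,dx\ge\frac1{12}\cdot\frac s{4\pi^2}\int_J\frac{dt}t .
\]
Thus $\int_Jdt/t\le96\pi^2$.

To estimate $\nu([x_1,x_2])$, write the points of $E$ as $-t$ with $0\le t\le2\pi-\ell$, and use
\[
\frac1{\ch{x+t}^2}\le\frac{\pi^2}4\Big(\frac1{(x+t)^2}+\frac1{(2\pi-x-t)^2}\Big).
\]
The second term in parentheses has double integral at most $1$, because $x\le\ell/2$. The integral of the first over $x\in[x_1,x_2]$ is at most $\min(1/x_1,\,1/t,\,x_2/t^2)$. Use these three bounds for $t\le x_1$, for $t\in J$ and for $t\ge x_2/3$, respectively. The resulting integral in $t$ is at most $1+96\pi^2+3$.
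\end{proof}

\subsection{The density}
We return to the line, and define the density of $P$ by
\[
k(z)=\|PS_z\|^2=\sum_{l=1}^n|e_l(z)|^2,
\]
where $(e_l)$ is an orthonormal basis of $P\Hc$. It has continuous boundary values $k_\pm$ in the interior of $E$. We need one estimate on the gaps and two on the arcs.

\begin{lem}\label{dens}
{\rm(a)} $\displaystyle\int_U\big|k-\mathbf 1_{U_n}u'\big|\,dx\le Cg$.

{\rm(b)} For every Borel set $W\subset E$ we have $\displaystyle\frac1{4\pi}\int_W(k_++k_-)\,dx\le n\mu(W)+g$.

{\rm(c)} For $x$ in the interior of $E$ and $c\in\C^n$ we have $|f_c(x)|^2\le\frac12\big(k_+(x)+k_-(x)\big)\Sf(c)$.
\end{lem}

\begin{proof}
(a) By Lemma \ref{inner}, the function $(1-|\varphi|^2)u'-k$ is nonnegative on $U$. Its integral is
\[
2\pi\Tr T(P_\varphi-P)\le2\pi(g-1).
\]
Next, $0\le e^{-2nG}-|\varphi|^2\le2\sum_lG(\cdot,y_l)$. By Lemma \ref{green}(a) we obtain
\[
\int_U\big|k-(1-e^{-2nG})u'\big|\,dx\le(2\pi+\pi^2)(g-1).
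\]
Finally, split $U$ into the sets $\{2^l<nG\le2^{l+1}\}$, $l\in\Z$. Each has $\nu$-measure at most $Cg$ by Lemma \ref{level}. On the $l$-th set, $|1-e^{-2nG}-\mathbf 1_{U_n}|$ is at most $2^{l+2}$ if $l<0$, and at most $\exp(-2^{l+1})$ if $l\ge0$. These bounds are summable.

(b) Lemma \ref{inner} gives
\[
k(z)\le S(z,z)(1-|\varphi(z)|^2)\le\frac{-2\log|\varphi(z)|}{|\Im z|}.
\]
So $k_\pm$ is at most twice the corresponding normal derivative of $nG(\cdot,i)+\sum_lG(\cdot,y_l)$. The sum of the two normal derivatives of $G(\cdot,y)$ is $2\pi$ times the density of harmonic measure seen from $y$. Integration over $W$ gives (b).

(c) Let $h$ be bounded and analytic on $\Omega$. The function $S_w-PS_w$ vanishes to order $n$ at $i$, so
\[
|\lambda_c(hS_w)|=|\lambda_c(hPS_w)|\le\sup|h|\,\sqrt{\Sf(c)k(w)} .
\]
Put $\psi(z)=\frac12(u(z)-\Re u_+(x))$. As $w\to x$ from $\C_\pm$, the function $S_w(z)$ converges near $z=i$ to $2\sinh(\psi(z)\pm i\pi/4)/(z-x)$. The difference of the two limits is $2\sqrt2\,i\cosh\psi(z)/(z-x)$.

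Take $h=1/\cosh\psi$, which is bounded by $\sqrt2$ because $|\Im\psi|<\pi/4$. Applied to $z\mapsto1/(x-z)$, the sum defining $\lambda_c$ gives $f_c(x)$. Hence $2|f_c(x)|\le\sqrt{\Sf(c)}\,\big(\sqrt{k_+(x)}+\sqrt{k_-(x)}\big)$, which implies (c).
\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}

In view of (\ref{Delta}), Theorem \ref{main} asserts that
\begin{equation}\label{goal}
\big|\Delta_n(E)-\tfrac1{16}\Per_n(E)\big|\le C\Nc_n(E).
\end{equation}
We first prove this with the total number of gaps on the right, and then show that the small gaps may be filled in. In the first three steps $E$ is a union of $g$ arcs. Whenever $\hat E\neq\T$ is a finite union of arcs obtained by filling in some of the gaps of $E$, we put hats on the quantities belonging to $\hat E$, and we write $W=\hat E\setminus E$.

{\it Step 1}: Show that $|\Delta_n(E)-\frac1{16}\Per_n(E)|\le Cg$.

{\it Step 2}: Show that $|\Delta_n(E)-\Delta_n(\hat E)|\le C(\hat g+n\hat\mu(W))$.

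{\it Step 3}: Deduce (\ref{goal}) for finite unions of arcs.

{\it Step 4}: Pass to sets with infinitely many gaps.

\medskip
{\bf Proof of Step 1:} Let $\Pi$ be multiplication by $\mathbf 1_{U_n}$, and put
\[
X=RP-\Pi R=\Pi^\perp RP-\Pi RP^\perp .
\]
We write $\|\cdot\|_2$ and $(\cdot,\cdot)_2$ for the Hilbert--Schmidt norm and inner product. On $U$ we have $\|PS_x\|^2=k(x)$ and $\|P^\perp S_x\|^2=u'(x)-k(x)$. Lemma \ref{dens}(a) therefore says that
\[
\varepsilon:=\|X\|_2^2=\frac1{2\pi}\int_{U\setminus U_n}k\,dx+\frac1{2\pi}\int_{U_n}(u'-k)\,dx\le Cg .
\]
We make two replacements, each at a cost $O(\varepsilon)$.

{\bf Observation 2}: $0\le\Tr P\log(I+T)P-\Delta_n\le4\varepsilon$.

This is the argument of Laptev and Safarov \cite{LS}. Put $\Lambda=(I+T)^{-1}$. Let $(e_l)$ be an orthonormal basis of $P\Hc$ made of eigenvectors of $P\Lambda P$, with eigenvalues $t_l$. By Theorem \ref{factor}, $\Delta_n=-\sum\log t_l$. The spectral measure of $\Lambda$ at $e_l$ lives on $[1/2,1]$, and has mean $t_l$ and variance $\|P^\perp\Lambda e_l\|^2$. Taylor's formula gives
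\[
0\le\log t_l-((\log\Lambda)e_l,e_l)\le2\|P^\perp\Lambda e_l\|^2 .
\]
The sum of the right sides is $\|[\Lambda,P]\|_2^2\le\|[T,P]\|_2^2$. This is at most $4\varepsilon$, because $[T,P]=R^*X-X^*R$.

{\bf Observation 3}: $|\Tr P\log(I+T)P-\Tr\Pi\log(I+RR^*)\Pi|\le\varepsilon$.

We use the following inequality \cite{Ki}. If $\mathbf A$ is bounded and self-adjoint, $\mathbf B$ is bounded, and $y$ has Lipschitz constant $1$ on the spectrum of $\mathbf A$, then $\|[y(\mathbf A),\mathbf B]\|_2\le\|[\mathbf A,\mathbf B]\|_2$. Take
\[
\mathbf A=\begin{pmatrix}0&R^*\\R&0\end{pmatrix},\qquad\mathbf B=\begin{pmatrix}P&0\\0&\Pi\end{pmatrix},\qquad y(s)=\frac{\log(1+s^2)}s .
\]
The function $y$ is odd, and $0\le y'\le1$ on $[-1,1]$. So $y(\mathbf A)$ has the same form as $\mathbf A$, with $R$ replaced by $Y=R\,\phi(T)$, where $\phi(t)=\log(1+t)/t$. The inequality gives $\|YP-\Pi Y\|_2^2\le\varepsilon$.

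Now $\log(I+T)=Y^*R$ and $\log(I+RR^*)=RY^*$. Also $\Pi R$ is Hilbert--Schmidt, because $\nu(U_n)<\infty$. The difference of the two traces is therefore
\[
(RP,YP)_2-(\Pi R,\Pi Y)_2=(\Pi^\perp RP,\Pi^\perp YP)_2-(\Pi RP^\perp,\Pi YP^\perp)_2 .
\]
By the Cauchy--Schwarz inequality its modulus is at most $\|X\|_2\,\|YP-\Pi Y\|_2\le\varepsilon$.

By Lemma \ref{diag}, $\Tr\Pi\log(I+RR^*)\Pi=\frac18\nu(U_n)=\frac1{16}\Per_n(E)$. Observations 2 and 3 now complete Step 1.

\medskip
{\bf Proof of Step 2:} Transfer both sets to the line, with $\infty$ in a gap of $\hat E$. Then $\Hc(E)\subset\Hc(\hat E)$, and $\|F\|_E\le\|F\|_{\hat E}$ for $F\in\Hc(E)$.

Fix $c\in\C^n$, and let $\hat F\in\Hc(\hat E)$ represent $\lambda_c$. Put $\hat\jmath=\hat F_+-\hat F_-$ and $\hat a=\hat F_++\hat F_-$. Define two nonnegative Hermitian forms by
\[
\mathsf N(c)=\frac1{4\pi}\int_W\big(|\hat F_+|^2+|\hat F_-|^2\big)dx,\qquad\mathsf M(c)=\hat\Lf(c)-\Lf(c)=\frac1\pi\int_W|f_c|^2dx .
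\]
Both $\int_W|\hat\jmath|^2$ and $\int_W|\hat a|^2$ are at most $8\pi\mathsf N(c)$. We claim that
\begin{equation}\label{stab}
-2\mathsf N\le\Sf-\hat\Sf\le12\mathsf N .
\end{equation}

For the lower bound, let $\Xi=\Cc(\mathbf 1_W\hat\jmath)$ and $F=\hat F-\Xi$. Then $F\in\Hc(E)$, and by (\ref{pyth})
\[
\Sf(c)\ge2\Re\lambda_c(F)-\|F\|_{\hat E}^2=\|\hat F\|^2_{\hat E}-\|\Xi\|^2_{\hat E}\ge\hat\Sf(c)-2\mathsf N(c).
\]

For the upper bound, let $\Cc_0:L^2(E)\to L^2(W)$ be the contraction $j\mapsto\Cc j|_W$, and put $\beta=\Cc_0^*(\hat a|_W)$. For every $F\in\Hc(E)$,
\begin{align*}
4\pi\lambda_c(F)&=\int_E\Big(F_+\overline{\hat F_+}+F_-\overline{\hat F_-}\Big)dx+\int_WF\,\overline{\hat a}\,dx\\
&=\int_E\Big(F_+\overline{(\hat F_++\beta)}+F_-\overline{(\hat F_--\beta)}\Big)dx .
\end{align*}
Consequently
\[
4\pi\Sf(c)\le\int_E\big(|\hat F_++\beta|^2+|\hat F_--\beta|^2\big)dx\le4\pi\hat\Sf(c)+2\Re\int_E\hat\jmath\,\bar\beta\,dx+2\int_E|\beta|^2dx .
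\]
The last term is at most $16\pi\mathsf N(c)$. On $W$ we have $\Cc_0(\hat\jmath|_E)=\hat F_+-\Xi_+$, so the middle integral equals $\int_W(\hat F_+-\Xi_+)\overline{\hat a}\,dx$. Its modulus is at most $16\pi\mathsf N(c)$. This proves (\ref{stab}).

From now on use $\hat\Sf$ as the inner product on $\C^n$, and regard the forms as matrices. Put $\mathsf Q=12\mathsf N+\mathsf M$. Both $\Sf-\hat\Sf$ and $\Lf-\hat\Lf$ lie between $-\mathsf Q$ and $\mathsf Q$. Lemma \ref{dens}(b) and (c), applied to $\hat E$, give
\[
\Tr\mathsf N=\frac1{4\pi}\int_W(\hat k_++\hat k_-)\,dx\le n\hat\mu(W)+\hat g,\qquad\Tr\mathsf M\le2\Tr\mathsf N .
\]
Hence $\Tr\mathsf Q\le14(n\hat\mu(W)+\hat g)$.

Restrict all the forms to the span of the eigenvectors of $\mathsf Q$ with eigenvalue at most $1/4$. This subspace has codimension at most $4\Tr\mathsf Q$. By (\ref{ratio}) and Observation 1, the restriction changes each of
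\[
\Delta_n(E)=\log\det\Sf-\log\det\Lf,\qquad\Delta_n(\hat E)=\log\det\hat\Sf-\log\det\hat\Lf
\]
by at most $4\log2\cdot\Tr\mathsf Q$. On the subspace all four forms are at least $1/4$. We apply the inequality $\log\det A-\log\det B\le\Tr B^{-1}(A-B)$ in both directions. It shows that the restricted log-determinants of $\Sf$ and $\hat\Sf$ differ by at most $4\Tr\mathsf Q$, and likewise for $\Lf$ and $\hat\Lf$. This completes Step 2.

\medskip
{\bf Proof of Step 3:} We work in the angle variable. We begin with two inequalities whose proofs do not require $E$ to have finitely many gaps. The first is
\begin{equation}\label{mass}
\hat\mu(I_j)\le Ch_j\qquad\text{for every gap } I_j\subset W .
\end{equation}
Let $I_j$ have midpoint $x_0$ and length $\ell$. The function (\ref{Gt}) formed with $\hat E$ is nonnegative and subharmonic, and its Riesz measure is the periodic extension of $\hat\mu$. It is at most $\widetilde G$, by monotonicity of Green functions. Jensen's formula on the circle $|w-x_0|=\ell$ gives the first inequality in
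\[
\hat\mu(I_j)\log2\le\sup_{|w-x_0|=\ell}\widetilde G(w)\le\max_{|x-x_0|\le\ell}\widetilde G(x+i\ell)\le C\widetilde G(x_0)\le Ch_j .
\]
The second holds because $\widetilde G(x+iy)$ is even in $y$ and increases with $|y|$. The third is Harnack's inequality in $(\C\setminus\R)\cup I_j$, whose constant is independent of $\ell$ by scaling. This proves (\ref{mass}).

Next, $n\hat G>1$ on $\hat U_n$, so formula (\ref{rho}) for $\hat E$ gives
\begin{equation}\label{cross}
\int_{\hat U_n}\int_W\frac{dy\,dx}{\ch{x-y}^2}\le\pi^2n\hat\mu(W).
\end{equation}

Now form $\hat E$ by keeping the gaps with $nh_j>1$, or a single gap if there are none, and filling in the rest. By (\ref{mass}),
\begin{equation}\label{count}
\hat g+n\hat\mu(W)\le C\Nc_n(E).
\end{equation}
After applying Step 1 to $\hat E$, and then Step 2, it remains to compare $\Per_n(E)$ with $\Per_n(\hat E)$. Since $\hat G\le G$, we have $\hat U_n\subset U_n\subset\hat U$, and
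\[
\Per_n(E)-\Per_n(\hat E)=2\nu(U_n\setminus\hat U_n)-\int_{\hat U_n}\int_W\frac{dy\,dx}{\ch{x-y}^2}.
\]
The last term is controlled by (\ref{cross}).

At a point of $U_n\setminus\hat U_n$, either $1<nG\le2$ or $n(G-\hat G)>1$. The first set has $\nu$-measure at most $C\hat g$, by Lemma \ref{level}. For the second, fix $x\in\hat U$. The function $G(x,\cdot)-\hat G(x,\cdot)$ is bounded and harmonic off $\hat E$, with boundary values $\mathbf 1_WG(x,\cdot)$. Hence
\[
G(x)-\hat G(x)=\int_WG(x,y)\,d\hat\mu(y).
\]
By Markov's inequality and Lemma \ref{green}(a), the second set has $\nu$-measure at most $\frac{\pi^2}2n\hat\mu(W)$. With (\ref{count}) we obtain $|\Per_n(E)-\Per_n(\hat E)|\le C\Nc_n(E)$, and (\ref{goal}) follows.

\medskip
{\bf Proof of Step 4:} Let $\sum h_j<\infty$. The Green functions of the sets $E^{(m)}$ increase to that of $E$ \cite[Theorem 4.4.6]{Ra}. Therefore $\Nc_n(E^{(m)})\le\Nc_n(E)$, and the corresponding sets $U_n^{(m)}$ increase to $U_n$, up to a countable set.

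Split the inner integral in $\Per_n(E^{(m)})$ into the parts over $E$ and over $E^{(m)}\setminus E$. The first part tends to $\Per_n(E)$ by monotone convergence. By (\ref{cross}) and (\ref{mass}) with $\hat E=E^{(m)}$, the second is at most $Cn\sum_{j>m}h_j$, which tends to zero. Using (\ref{limit}), we may let $m\to\infty$ in the inequality (\ref{goal}) for $E^{(m)}$. Theorem \ref{main} is proved. \qed

\section{Appendix}

Here we derive (\ref{fay}). Let $\mathcal X$ be the compact Riemann surface of
\[
m^2=\prod_{k=1}^g\frac{z-b_k}{z-a_k},
\]
which has genus $g-1$. We identify $\Omega$ with the sheet $m=e^{u(z)}$. The involution $\sigma(z,m)=(\bar z,-\bar m)$ exhibits $\mathcal X$ as the double of $\Omega$. Its fixed set consists of $g$ ovals, lying over the intervals of $E$.

Given a canonical homology basis, let $\theta[\delta]$ be the theta function with characteristic $\delta=(\delta',\delta'')$, and let $\mathsf E$ be the prime form. Inside a theta function, points stand for their images under the Abel map. We use three results from \cite[Chapters I and II]{Fay}.

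\begin{enumerate}
\item[(F1)] (Corollary 2.19.) Suppose $\theta[\delta](0)\ne0$, and put $s_\delta(p,q)=\theta[\delta](p-q)/(\theta[\delta](0)\mathsf E(p,q))$. Then
\[
\det[s_\delta(p_j,q_l)]=\pm\frac{\theta[\delta](\sum p_j-\sum q_j)}{\theta[\delta](0)}\ \frac{\prod_{j<l}\mathsf E(p_j,p_l)\mathsf E(q_j,q_l)}{\prod_{j,l}\mathsf E(p_j,q_l)} .
\]
\item[(F2)] To the partition of the branch points into $\{a_k\}$ and $\{b_k\}$ corresponds a half-integer characteristic $\delta$ with $\theta[\delta](0)\ne0$, for which
\[
s_\delta(p,q)^2=\frac{(m(p)+m(q))^2}{4m(p)m(q)}\,\frac{dz(p)\,dz(q)}{(z(p)-z(q))^2}.
\]
\item[(F3)] $d_p\log(\mathsf E(p,q)/\mathsf E(p,q'))$ is the differential of the third kind with residues $1$ at $q$ and $-1$ at $q'$, and with vanishing periods along $a$-cycles which avoid the chosen path from $q'$ to $q$.
\end{enumerate}
When $g=1$ the theta functions equal $1$, and (F1) is Cauchy's determinant formula.

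\smallskip
{\it 1. The periods.} For $k\le g-1$, take the $k$-th oval as the $k$-th $b$-cycle. As $a$-cycles take the doubles of disjoint paths in $\C_+$ from $[a_g,b_g]$ to $[a_k,b_k]$. The differentials $\partial\omega_k=\frac12(d\omega_k+i\,{*d\omega_k})$ extend holomorphically to $\mathcal X$ by reflection. Their $a$-periods are $\delta_{kl}$, and by Green's formula their matrix of $b$-periods is $\frac i2\Gamma$. So $\theta[0]$ is the function (\ref{theta}).

We define the Abel map and the prime form by continuation in the disc obtained by joining $\C_+$ to $\sigma\C_+$ along $(a_g,b_g)$, using $z$ as the coordinate. Then the image of $z-\sigma z$ is $\bom(z)$. By (F2) we have $s_\delta(z,\sigma w)=\pm\frac i2S(z,w)$ for $z,w\in\C_+$, with a constant sign.

\smallskip
{\it 2. The characteristic is zero.} The function $\theta[\delta]$ is real on real vectors. Also $\theta[\delta](\bom(z))\ne0$ on $\C_+$, because $S(z,z)>0$. As $z$ moves from $[a_g,b_g]$ to $[a_k,b_k]$, the vector $\bom(z)$ moves from $0$ to the $k$-th unit vector, and $\theta[\delta]$ is multiplied by $e^{2\pi i\delta_k'}$. It cannot change sign, so $\delta'=0$.

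Next fix a point $q$ on the $k$-th oval, not a branch point, and let $p$ go once around that oval, starting from $q$. The function $m$ is injective on the oval. Hence $m(p)+m(q)$ vanishes only at the other point with $z(p)=z(q)$, and there the zero is simple. By (F2), $\theta[\delta](p-q)=\theta(p-q+\delta'')$ never vanishes. It is real, because $p-q$ is purely imaginary. After a full turn it has been multiplied by a positive number times $e^{2\pi i\delta''_k}$. So $\delta''=0$.

\smallskip
{\it 3. The prime forms.} Extend $G(\cdot,w)$ to $\mathcal X$ so that it is odd under $\sigma$. The differential $-2\partial G(\cdot,w)$ has residues $1$ at $w$ and $-1$ at $\sigma w$. Its $a$-periods vanish, since $G=0$ at both ends of the paths chosen above. These paths can be taken to avoid an arc from $w$ to $(a_g,b_g)$. By (F3), $\log|\mathsf E(p,w)/\mathsf E(p,\sigma w)|+G(p,w)$ does not depend on $p$. Comparing $p=z$ with $p=\sigma z$, we obtain
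\[
\left|\frac{\mathsf E(z,w)\,\mathsf E(\sigma z,\sigma w)}{\mathsf E(z,\sigma w)\,\mathsf E(\sigma z,w)}\right|=e^{-2G(z,w)} .
\]
Letting $z\to w$ gives $|\mathsf E(w,\sigma w)|^{-1}=\mathsf c(w)$.

Now take absolute values in (F1), with $p_j=z_j$ and $q_j=\sigma z_j$. The determinant in (\ref{fay}) is a Gram determinant, and $\theta$ is positive on real vectors by Poisson summation. The result is (\ref{fay}). \qed

\section{Conclusions}

We have shown that the partition function (\ref{Dn}) can be described without fixing the number of arcs or their shape.

\noindent$\bullet$ The capacity and the theta function factor out exactly. What remains is the determinant of a matrix with spectrum in $[1/2,1]$.

\noindent$\bullet$ The logarithm of that determinant is $-\frac1{16}\Per_n(E)$, up to a bounded error for each gap that is visible at scale $n$. The same holds for the sine kernel determinant.

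\noindent$\bullet$ On every closed set of positive length, the explicit factors give the norms of the orthogonal polynomials to within a factor of two.

We have not computed the remainder $r_n(E)$ itself, and Theorem \ref{main} says nothing when the Parreau--Widom sum diverges. It would also be interesting to know whether Corollary \ref{energy} has a counterpart at other inverse temperatures, where there is no Gram determinant to work with.

\end{document}
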